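\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Optimal orders for degenerate Bellman equations]
{Optimal orders of convergence of difference approximations for degenerate Bellman equations with variable linear and quasilinear operators}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For degenerate elliptic Bellman equations with variable coefficients, whose first-order terms are dominated by the diffusion, the monotone central difference scheme is shown to converge with order one if the data and the solution are Lipschitz continuous, and with order two if they are in $C^{1,1}$. Both statements hold up to logarithmic factors, and both orders are optimal. The first-order terms may be nonconvex.
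\end{abstract}

\maketitle

\section{Introduction}

We determine, up to logarithmic factors, the rate of convergence of the standard monotone difference scheme for the Bellman equation
\begin{equation}\label{eq}
\sup_{\alpha\in A}\big[a^\alpha_k(x)D_k^2u+f^\alpha(Du,u,x)\big]=0\quad\text{in }\bR^d .
\end{equation}
Here $D_k$ are derivatives in finitely many fixed directions. The coefficients $a_k^\alpha\ge0$ depend on $x$ and may vanish. The function $f^\alpha$ may be nonconvex in the gradient, provided that its slope in $D_ku$ is at most a constant times $\sqrt{a_k^\alpha}$. If $h$ is the mesh size, the error turns out to be $O(h\ln^8(1/h))$ when the data and $u$ are Lipschitz continuous, and $O(h^2\ln^m(1/h))$ when they are in $C^{1,1}$. In particular, for smooth weakly nondegenerate equations the scheme essentially attains its order of consistency, although $u$ need not be in $C^2$.

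Convergence of monotone schemes was proved by Barles and Souganidis \cite{BS}. The first rates for Bellman equations are due to Krylov \cite{Kr97}, \cite{Kr00}. They rest on giving the equation and the scheme symmetric roles and on shaking the coefficients. For general monotone schemes we refer to Barles and Jakobsen \cite{BJ} and, for a recent result in domains, to \cite{XY}. For \eqref{eq} with linear operators and Lipschitz coefficients the rate $h^{1/2}$ is proved in \cite{Kr05} and \cite{DK3}. Dong and Krylov obtained the rates $h$ and $h^2$ in two special situations: for constant coefficients \cite{DK1}, where $h^2$ requires additional structure, and for linear equations \cite{DK2}. Nonconvex equations are treated in \cite{CS}, \cite{Tu}, \cite{Kr14} under uniform ellipticity, with an unspecified exponent, and in \cite{GTZ} when the diffusion is not controlled.

Our starting point is the article \cite{Kr07} on a priori estimates for difference equations. Two applications are proposed there. One is a first error bound for degenerate quasilinear operators with Lipschitz coefficients. The other is the rate $h^{2/3}$ for weakly nondegenerate elliptic equations with $C^{1,1}$ coefficients. The rate $h^{2/3}$ was later established in \cite{Kr12} for uniformly nondegenerate equations in domains, and we know of no better rate in the literature for general Bellman equations with variable coefficients. For elliptic schemes without upwind terms, Theorems \ref{thm1} and \ref{thm2} solve the two problems with the orders one and two.

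The exponents $1/2$ and $2/3$ arise as follows. If $u$ is mollified at scale $\varepsilon$, the variation of the coefficients produces an error of order $\varepsilon$. Replacing derivatives with differences costs $h^2\varepsilon^{-3}$ for Lipschitz $u$ and $h^2\varepsilon^{-2}$ for $u\in C^{1,1}$. It is pointed out in \cite{Kr12} that, with variable coefficients, this balance does not go beyond $h^{2/3}$.

We estimate these errors only on average with respect to the occupation measure of a nearly optimal Markov chain. Each translate of a supersolution has a residual which is nonnegative up to such errors, and the mean of the residual is known from the adjoint equation. This bounds its $L_1$ norm. Two inequalities of Bernstein type then bound the errors by a small multiple of the same $L_1$ norms, and the estimate closes with $\varepsilon$ only logarithmically larger than $h$. The main ingredient is an $L_1$ inequality (Lemma \ref{lem-lin}) which holds for every chain, however degenerate and irregular its coefficients are.

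We keep Krylov's idea of symmetry, and we use his gradient estimate from \cite{Kr07}. Integrating Bernstein identities against an adjoint solution is the adjoint method of Evans \cite{Ev}. It was applied to schemes for first-order equations in \cite{CGT} and \cite{BC}, and combined with a commutation lemma for degenerate diffusions in \cite{MT}. Lemma \ref{lem-lin} is related to the inequalities for frequency localized functions in \cite[Chapter 2]{BCD}. The smoothing in Section \ref{sec5} is a quadratic truncation of the Cole--Hopf transform.

\section{Setting and main results}\label{sec2}

Fix $\lambda>0$, $K\ge2$, and vectors $\ell_1,\dots,\ell_n$ which span $\bR^d$ and satisfy $|\ell_k|\le K$. Let $D_k$ be the derivative along $\ell_k$ and $Du=(D_1u,\dots,D_nu)$. Set $T_y\phi(x)=\phi(x+y)$ and
$$
\delta^\pm_{h,k}=\pm\frac{T_{\pm h\ell_k}-1}{h},\qquad
\delta_{h,k}=\frac{\delta^+_{h,k}+\delta^-_{h,k}}2,\qquad
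\Delta_{h,k}=\frac{\delta^+_{h,k}-\delta^-_{h,k}}{h}.
$$
We write $\delta_h=(\delta_{h,1},\dots,\delta_{h,n})$, $\delta_{0,k}=D_k$, and $\Delta_{0,k}=D_k^2$. In differential and difference operators, repeated indices are summed.

Let $A$ be a countable set. Under the assumptions below this is no restriction, since any family of data has a countable subfamily which is dense for locally uniform convergence. For $\alpha\in A$ we are given functions $a^\alpha_k(x)$ on $\bR^d$ and $f^\alpha(p,\psi,x)$ on $\bR^n\times\bR\times\bR^d$.

\begin{assumption}\label{A1}
(i) We have $0\le a_k^\alpha\le K$, and $\sqrt{a_k^\alpha}$ is Lipschitz continuous with constant $K$.

(ii) The function $f^\alpha$ is locally Lipschitz continuous, $|f^\alpha(0,0,x)|\le K$, and almost everywhere
$$
|D_{p_k}f^\alpha|\le K\sqrt{a_k^\alpha},\quad -K\le D_\psi f^\alpha\le-\lambda,\quad |D_xf^\alpha|\le K(1+|p|+|\psi|).
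$$
\end{assumption}

The approximating equation is
\begin{equation}\label{scheme}
\sup_{\alpha\in A}\big[(a_k^\alpha+\nu h^2)\Delta_{h,k}u_h+f^\alpha(\delta_hu_h,u_h,x)\big]=0\quad\text{in }\bR^d,
\end{equation}
where the constant $\nu\in[0,K^2]$ serves to make it monotone.

\begin{assumption}\label{A2}
For $h\in(0,1/K]$ we have $h|D_{p_k}f^\alpha|\le a_k^\alpha+\nu h^2$.
\end{assumption}

\begin{remark}
Assumption \ref{A2} always holds with $\nu=K^2$. It holds with $\nu=0$ if $|D_{p_k}f^\alpha|\le Ka_k^\alpha$, in particular if there are no first-order terms. The bound $|D_{p_k}f^\alpha|\le K\sqrt{a_k^\alpha}$ is the one imposed on quasilinear terms in \cite{Kr07}. Conversely, taking $h$ comparable to $\sqrt{a_k^\alpha}$, one sees that such a bound is necessary for \eqref{scheme} to be monotone for all small $h$.
\end{remark}

Assumptions \ref{A1} and \ref{A2} are in force throughout. Equation \eqref{eq} then has a unique bounded viscosity solution $u$ (see \cite{CIL}). For $h\le1/K$, equation \eqref{scheme} has a unique bounded solution $u_h$ by the contraction principle, and $|u|,|u_h|\le K/\lambda$. We also have the usual consequence of monotonicity:
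\begin{equation}\label{stab}
\sup|w-u_h|\le E/\lambda
\end{equation}
whenever $w$ is bounded and the left-hand side of \eqref{scheme}, evaluated on $w$, is at most $E$ in absolute value.

\begin{theorem}\label{thm1}
Suppose that $u$ is Lipschitz continuous with constant $K$. Then for $h\in(0,1/K]$
$$
\sup_{\bR^d}|u-u_h|\le Nh\ln^8(1/h),\qquad N=N(n,\lambda,K).
$$
\end{theorem}

This theorem is proved in Section \ref{sec5}. It is classical that $u$ is Lipschitz continuous when $\lambda$ is large compared with the Lipschitz constants in $x$ of $\sqrt{a_k^\alpha}$ and of the first-order terms. No nondegeneracy is needed for that.

\begin{assumption}\label{A3}
The functions $a_k^\alpha$ and $f^\alpha$ have locally Lipschitz first derivatives. The second derivatives of $a_k^\alpha$ are bounded by $K$, and those of $f^\alpha$ in $(p,\psi,x)$ by $K(1+|p|+|\psi|)$.
\end{assumption}

\begin{theorem}\label{thm2}
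Let Assumption \ref{A3} hold and suppose that $\|u\|_{C^{1,1}}\le K$. Then for $h\in(0,1/K]$
$$
\sup_{\bR^d}|u-u_h|\le Nh^2\ln^{4n+8}(1/h),\qquad N=N(n,\lambda,K).
$$
\end{theorem}

The proof is given in Section \ref{sec6}. No smoothness of $u_h$ is assumed, and neither is the structural condition on the vectors $\ell_k$ used for second differences in \cite{Kr07} and \cite{Kr12}.

\begin{corollary}\label{cor}
Let $a_k^\alpha=(\sigma_k^\alpha)^2$ and $f^\alpha=b_k^\alpha p_k-c^\alpha\psi+f_0^\alpha$, where $\sigma_k^\alpha,b_k^\alpha,c^\alpha,f_0^\alpha$ are bounded in $C^{1,1}(\bR^d)$ uniformly in $\alpha$. Suppose that the equation is weakly nondegenerate:
$$
\inf_{x}\sup_{\alpha\in A}a_k^\alpha(x)>0,\qquad k=1,\dots,n.
$$
If $\inf_{\alpha,x}c^\alpha$ exceeds a constant determined by the $\ell_k$ and the $C^{1,1}$ norms of $\sigma_k^\alpha$ and $b_k^\alpha$, then $|u-u_h|\le Nh^2\ln^{4n+8}(1/h)$ for small $h$, with $N$ independent of $h$.
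\end{corollary}

Indeed, under exactly these conditions $u\in C^{1,1}(\bR^d)$ by the classical results of Krylov and Lions (see \cite[Chapter 4]{Kr80} and \cite{Li}). Hence Theorem \ref{thm2} applies with a suitable $K$.

\section{Some technical tools}\label{sec3}

From now on $N$ and the constants in $O(\cdot)$ depend only on $n,\lambda,K$. Since $u$ and $u_h$ are bounded, we may assume that $h$ is as small as we like in terms of these parameters. Set
$$
\Lambda=\ln(1/h),\qquad \theta=\Lambda^{-4},\qquad \eta=h\Lambda .
$$

Fix $\bar x\in\bR^d$ and replace every function $\phi(x)$ with $\phi(\bar x+z_k\ell_k)$, $z\in\bR^n$. The difference equations keep their form, and the assumptions remain valid with a larger $K$. The substitution maps $\bR^n$ onto $\bR^d$, so statements holding almost everywhere are preserved too. Thus in all estimates we may assume that $d=n$ and that the $\ell_k=e_k$ are the coordinate vectors. The qualitative convergence theorem of \cite{BS} will be applied before this substitution.

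Fix $s\in(0,h]$, $x_0\in\bR^n$, and the lattice $Z=x_0+s\bZ^n$. Let $a_k,q_k,\beta_k$ be arbitrary bounded functions on $Z$ such that
$$
0\le a_k\le K,\qquad a_k\le q_k,\qquad s|\beta_k|\le q_k .
$$
Introduce $\cA=q_k\Delta_{s,k}+\beta_k\delta_{s,k}$ and $\cL=1-\theta\cA$. Then
\begin{equation}\label{rates}
\cA\phi(x)=\sum_{k,\pm}\pi_k^\pm(x)\big(\phi(x\pm se_k)-\phi(x)\big),\qquad \pi_k^\pm\ge\frac{a_k}{2s^2}.
\end{equation}
Thus $\cA$ generates a Markov chain with bounded jump rates. Start the chain at $x_0$, and let $\langle\cdot\rangle$ be the integral against its distribution at an independent exponential time with mean $\theta$. This is a probability measure on $Z$, and
\begin{equation}\label{adj}
\langle\cL\phi\rangle=\phi(x_0)\quad\text{for all bounded }\phi .
\end{equation}
For a function $v$ on $\bR^n$, the expression $\cL T_yv$ means $\cL$ applied to the restriction of $T_yv$ to $Z$. The coefficients of $\cL$ are not translated.

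\begin{lemma}\label{lem-quad}
For any $k$ and bounded $V$ we have
$$
\theta\langle\sqrt{a_k}\,|\delta_{s,k}V|\rangle\le\big(2\theta\,\sup|V|\,\langle|\cL V|\rangle\big)^{1/2}.
$$
\end{lemma}

\begin{proof}
We have $\cL(V^2)=2V\cL V-V^2-\theta\Gamma$, where
$$
\Gamma=\sum_{j,\pm}\pi_j^\pm s^2(\delta^\pm_{s,j}V)^2\ge a_k(\delta_{s,k}V)^2 .
$$
By \eqref{adj}, $\langle\cL(V^2)\rangle\ge0$. Hence $\theta\langle\Gamma\rangle\le2\sup|V|\langle|\cL V|\rangle$, and it remains to use the Cauchy--Schwarz inequality.
\end{proof}

The next inequality is linear in $V$ and gains two derivatives rather than one. For $r>0$ and $\kappa\ge1$, let $H_r$ be the space $L_2(\bR,m(\tau)\,d\tau)$ with
$$
m(\tau)=r^{-1}\big(1+\tau^2/(\kappa r)^2\big)^{-4}.
$$

\begin{lemma}\label{lem-lin}
There are absolute constants $\kappa$ and $N$ with the following property. Let $r\ge2s$, and let $V$ be a smooth bounded function on $\bR^n$ whose Fourier transform is supported in $\{1/2\le r|\xi_k|\le2\}$. Then
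$$
\theta\langle a_k|V|\rangle\le Nr^2\big\langle\|\cL T_{\tau e_k}V\|_{H_r}\big\rangle,
$$
where the norm is taken in the variable $\tau$.
\end{lemma}

\begin{proof}
For $x\in Z$ let $W(x)\in H_r$ be the function $\tau\mapsto V(x+\tau e_k)$, and let $G(x)=\|W(x)\|$. Fix $x$, omit it from the notation, and put
$$
W_\pm=W(x\pm se_k),\qquad G_\pm=\|W_\pm\| .
$$
Observe that $W_\pm$ is the translate of $W$ by $\pm s$ in $\tau$.

Take an even $\tilde\chi\in C_0^\infty(\{1/4<|\xi|<4\})$ equal to one for $1/2\le|\xi|\le2$. The functions
$$
\tilde\chi(\xi)\,\frac{s/r}{e^{\pm i\xi s/r}-1}
$$
are bounded in $C_0^\infty$ uniformly for $s/r\le1/2$. Therefore $W$ is the convolution of $(r/s)(W_\pm-W)$ with a kernel $r^{-1}\Phi(\cdot/r)$, where $\Phi$ belongs to a fixed bounded subset of the Schwartz space. Translation by $\tau'$ has norm at most $4(1+\tau'^2/r^2)^2$ in $H_r$ for any $\kappa\ge1$. Hence there is an absolute constant $N_1\ge1$ such that
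\begin{equation}\label{poinc}
G\le N_1(r/s)\|W_\pm-W\| .
\end{equation}
On the other hand, $|m'|\le4m/(\kappa r)$, which gives $|G_\pm-G|\le4sG/(\kappa r)$. We choose $\kappa=8N_1$.

If $G>0$, set $e=W/G$. Then by \eqref{poinc}
$$
G_\pm-(e,W_\pm)=\frac{\|W_\pm-W\|^2-(G_\pm-G)^2}{2G}\ge\frac{3s^2}{8N_1^2r^2}\,G .
$$
Also $G(x')\ge(e,W(x'))$ for all $x'$, with equality at $x'=x$. In view of \eqref{rates},
$$
\cL G\le(e,\cL W)-\frac{3\theta a_k}{8N_1^2r^2}\,G .
$$
If $G=0$, this inequality holds with $e=0$. Since $\langle\cL G\rangle=G(x_0)\ge0$, we obtain $\theta\langle a_kG\rangle\le Nr^2\langle\|\cL W\|\rangle$.

Finally, $W$ is unchanged by the multiplier $\tilde\chi(r\xi)$. Evaluating this convolution at $\tau=0$ and using the Cauchy--Schwarz inequality gives $|V(x)|\le NG(x)$. The lemma is proved.
\end{proof}

\section{Conditional estimates of the errors}\label{sec4}

We keep the notation of Section \ref{sec3}. Take $\varepsilon\in[\eta\Lambda,1]$ and set
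$$
\omega(y)=|y|^2+\varepsilon^2 .
$$
Let $v$ be a smooth function, bounded together with its derivatives. Suppose that for a constant $M>0$
\begin{equation}\label{vcond}
|D^2v|\le M,\qquad v=v_1+v_2,\qquad |D^3v_2|+|D^4v_2|\le M,
\end{equation}
where $v_1$ is bounded and its Fourier transform is supported in $\{|\xi|\le1/\eta\}$. Given bounded functions $G_0:Z\to\bR$ and $G_1:Z\to\bR^n$, introduce
\begin{equation}\label{resid}
R_y=\cL T_yv-G_0-y\cdot G_1,\qquad Q=M+\sup_{y\in\bR^n}\frac{\langle|R_y|\rangle}{\omega(y)} .
\end{equation}
Clearly $Q<\infty$. We first show that all the errors we shall meet are small compared with $Q$.

\begin{lemma}\label{lem-err}
For any $k$, $y\in\bR^n$, and $t\in[0,h]$, each of the quantities
\begin{gather}
\theta\langle a_k|T_y(\Delta_{t,k}-D_k^2)v|\rangle,\label{e1}\\
\theta\varepsilon\eta\Lambda\langle\sqrt{a_k}\,|T_yD\Delta_{t,k}v|\rangle,\label{e2}\\
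\theta\langle\sqrt{a_k}\,|T_y(\delta_{t,k}-D_k)v|\rangle,\label{e3}\\
\theta|y|\langle\sqrt{a_k}\,|D_k^2(T_yv-v)|\rangle\label{e4}
\end{gather}
is at most $NQ\omega(y)/\Lambda$. If $G_1=0$ and $|Dv|\le M\varepsilon$, the same is true of
\begin{equation}\label{e5}
\theta\langle\sqrt{a_k}\,|\delta_{s,k}(T_yv-v)|\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Take an even $\chi\in C_0^\infty(-2,2)$ equal to one on $[-1,1]$. Let $r$ run through those of the numbers $\eta,2\eta,4\eta,\dots$ which are less than one, and let $r_*$ be the next number in this sequence. There are at most $N\Lambda$ values of $r$. We split $v$ by means of the Fourier multipliers
\begin{equation}\label{LP}
1=\big(1-\chi(\eta\zeta)\big)+\sum_r\big(\chi(r\zeta)-\chi(2r\zeta)\big)+\chi(r_*\zeta),
\end{equation}
where $\zeta$ is either $\xi_k$ or $|\xi|$. The parts of $v$ given by the first and the last multiplier are called the outer parts. The remaining parts are denoted by $v^r$. The first multiplier annihilates $v_1$.

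Below, $\psi_r$ denotes various kernels on $\bR$ or $\bR^n$ with Fourier transform $\hat\psi(r\xi)$, where $\hat\psi$ is supported in $\{1/2\le|\xi|\le2\}$ and its derivatives are bounded by constants of type $N$. Such kernels annihilate affine functions.

{\em Estimating \eqref{e1}.} Use \eqref{LP} with $\zeta=\xi_k$. By \eqref{vcond}, the derivative $D_k^4$ of each outer part is bounded by $NM$. So these parts contribute at most $NMh^2$.

The symbol of $\Delta_{t,k}-D_k^2$ is $t^2\xi_k^4$ times a smooth function of $t\xi_k$. Hence
$$
T_y(\Delta_{t,k}-D_k^2)v^r=t^2r^{-4}V,\qquad V=T_y(\psi_r*v),
$$
with a one-dimensional convolution in $x_k$. By \eqref{resid},
$$
\cL T_{\tau e_k}V=\int_\bR\psi_r(\tau-\tau')R_{y+\tau'e_k}\,d\tau' .
$$
Moreover, $\|\psi_r(\cdot-\tau')\|_{H_r}\le Nr^{-1}(1+|\tau'|/r)^{-4}$. Minkowski's inequality and the definition of $Q$ therefore give
$$
\big\langle\|\cL T_{\tau e_k}V\|_{H_r}\big\rangle\le NQ(\omega(y)+r^2).
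$$
By Lemma \ref{lem-lin}, the contribution of $v^r$ is at most $NQh^2(\omega(y)r^{-2}+1)$. Summing over $r$, we bound \eqref{e1} by
$$
NQh^2\big(\omega(y)\eta^{-2}+\Lambda\big)\le NQ\omega(y)/\Lambda .
$$

{\em Estimating \eqref{e2}--\eqref{e4}.} Now use \eqref{LP} with $\zeta=|\xi|$. The third derivatives of the outer parts are bounded by $NM$. Let $D^j$ be a derivative of order $j=0$ or $1$. The symbol of $\delta_{s,k}$ is $i\xi_k$ times a smooth function of $s\xi_k$, which is bounded away from zero for $|\xi|\le2/r$. Hence
$$
T_yD^jD_k^2v^r=r^{-1-j}\delta_{s,k}V,\qquad V=T_y(\psi_r*v),
$$
this time with an $n$-dimensional convolution. Here $|V|\le NMr^2$, and $\langle|\cL V|\rangle\le NQ(\omega(y)+r^2)$ by \eqref{resid}. Since $M\le Q$, Lemma \ref{lem-quad} yields
\begin{equation}\label{piece}
\theta\langle\sqrt{a_k}\,|T_yD^jD_k^2v^r|\rangle\le N\sqrt\theta\,Qr^{-j}\big(\omega^{1/2}(y)+r\big).
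\end{equation}

Take $j=1$ and sum over $r$. Then \eqref{e2} with $t=0$ is at most
$$
N\sqrt\theta\,Q\varepsilon\eta\Lambda\big(\omega^{1/2}(y)\eta^{-1}+\Lambda\big)\le N\sqrt\theta\,\Lambda Q\omega(y)=NQ\omega(y)/\Lambda .
$$
The function $\Delta_{t,k}v$ is an average of translates of $D_k^2v$ by at most $h$. Likewise, $(\delta_{t,k}-D_k)v$ is $t^2/6$ times an average of such translates of $D_k^3v$. These translations change $\omega(y)$ by a bounded factor, and $h^2\le\varepsilon\eta\Lambda$. This proves the estimates of \eqref{e2} and \eqref{e3} for all $t$.

To estimate \eqref{e4}, we claim that for every $r$
$$
\theta\langle\sqrt{a_k}\,|D_k^2(T_yv^r-v^r)|\rangle\le N\sqrt\theta\,Q\omega^{1/2}(y).
$$
For $r\le|y|$, apply \eqref{piece} with $j=0$ to the two terms separately. For $r>|y|$, write $T_y-1=\int_0^1y\cdot DT_{\tau y}\,d\tau$ and apply \eqref{piece} with $j=1$. Summing over $r$ and adding the outer parts, we bound \eqref{e4} by
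$$
N\sqrt\theta\,\Lambda Q\omega(y)+N\theta M|y|^2\le NQ\omega(y)/\Lambda .
$$

{\em Estimating \eqref{e5}.} Apply Lemma \ref{lem-quad} to $V=T_yv-v$. Here $|V|\le M\varepsilon|y|\le Q\omega(y)$ and $\cL V=R_y-R_0$, so the result is at most $2\sqrt\theta\,Q\omega(y)$. The lemma is proved.
\end{proof}

The next lemma closes the estimate.

\begin{lemma}\label{lem-close}
Suppose that for every $y$ we have $R_y\ge-E_y$, where $E_y\ge0$ and
$$
\langle E_y\rangle\le N_0(B+Q/\Lambda)\,\omega(y)
$$
with constants $N_0\ge1$ and $B\in[0,M]$. If $\Lambda\ge8N_0$, then
$$
\langle G_0\rangle\le v(x_0)+12N_0^2(B+M/\Lambda)\varepsilon^2 .
$$
\end{lemma}

\begin{proof}
We may assume that $v(x_0)\le\langle G_0\rangle$. Then by \eqref{adj}
$$
\langle R_y\rangle+\langle R_{-y}\rangle=v(x_0+y)+v(x_0-y)-2\langle G_0\rangle\le M|y|^2 .
$$
Since $|R_y|\le R_y+2E_y$, it follows that
$$
\langle|R_y|\rangle+\langle|R_{-y}|\rangle\le\big(M+4N_0M+4N_0Q/\Lambda\big)\omega(y).
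$$
Thus $Q\le6N_0M+Q/2$, that is, $Q\le12N_0M$. It remains to note that $\langle G_0\rangle-v(x_0)=-\langle R_0\rangle\le\langle E_0\rangle$.
\end{proof}

\begin{remark}\label{rem-kernel}
We shall verify \eqref{vcond} for two kernels $\gamma(x)=\varepsilon^{-n}\gamma_0(x/\varepsilon)$:

(a) $\varepsilon=h\Lambda^4$, and $\gamma_0$ is the standard mollifier, proportional to $\exp(-1/(1-|x|^2))$ in the unit ball;

(b) $\varepsilon=h\Lambda^2$, and $\gamma_0$ is the standard Gaussian density.

\noindent
In case (a), $\hat\gamma_0$ and its derivatives are $O(\exp(-c|\xi|^{1/2}))$ for some $c>0$, and $\varepsilon/\eta=\Lambda^3$. In case (b) they are $O(\exp(-c|\xi|^2))$, and $\varepsilon/\eta=\Lambda$. Put $\hat\gamma_1=\chi(4\eta|\xi|)\hat\gamma$, which is supported in $\{|\xi|\le1/(2\eta)\}$. In both cases, for any fixed $j$, the function $(1+|x|)^{n+1}|D^j(\gamma-\gamma_1)|$ is uniformly smaller than any fixed power of $h$ once $h$ is small.
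\end{remark}

\section{Proof of Theorem \ref{thm1}}\label{sec5}

In this section $\varepsilon$ and $\gamma$ are taken from Remark \ref{rem-kernel}(a).

We first pass to an auxiliary equation with a large zeroth-order coefficient. Let $K_1$ be a constant to be chosen, not less than $\sup|Du|$. Let $\bar p$ be obtained from $p$ by truncating each coordinate to $[-K_1,K_1]$, and set
$$
F^\alpha(p,x)=f^\alpha(\bar p,u(x),x).
$$
For $t\in(0,h]$, let $w_t$ be the bounded solution of
\begin{equation}\label{aux1}
w_t=u+\theta\sup_{\alpha\in A}\big[(a_k^\alpha+\nu t^2)\Delta_{t,k}w_t+F^\alpha(\delta_tw_t,x)\big].
\end{equation}
We have $|w_t|\le N$. The differential equation corresponding to $t=0$ satisfies the comparison principle \cite{CIL}, and $u$ is its viscosity solution. By \cite{BS}, $w_t\to u$ pointwise as $t\downarrow0$ with $h$ fixed.

\begin{lemma}\label{lem-lip}
One can choose $K_1=K_1(n,\lambda,K)$ so that $|\delta^\pm_{t,k}w_t|\le K_1$ for all $t\in(0,h]$ and all $k$.
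\end{lemma}

\begin{proof}
We use the following particular case of \cite[Theorem 2.5 and Remark 2.7]{Kr07}. Let $\tilde a_k^\alpha\ge0$ and $\tilde F^\alpha(p,x)$ be bounded, let $\sqrt{\tilde a_k^\alpha}$ be Lipschitz continuous with constant $K_0\ge1$, and let
$$
|D_{p_k}\tilde F^\alpha|\le K_0\sqrt{\tilde a_k^\alpha},\qquad |D_x\tilde F^\alpha|\le K_3 .
$$
There are constants $\lambda_0(n,K_0)\ge1$ and $N^*(n,K_0,K_3)$ such that, if
$$
\sup_{\alpha\in A}\big[\tilde a_k^\alpha\Delta_{t,k}w+\tilde F^\alpha(\delta_tw,x)\big]=\lambda_0w
$$
in a finite box of $t\bZ^n$, then in this box $|\delta^\pm_{t,k}w|\le N^*(1+\max|w|+E)$. Here $E$ is the largest of the $|\delta^\pm_{t,j}w|$ at the boundary points of the box.

Take $\zeta\in C_0^\infty(\bR^n)$ with $0\le\zeta\le1$ and $|D\zeta|\le1$. Let $w$ solve \eqref{aux1} with $\theta\zeta^2$ in place of $\theta$. This equation is still monotone, $|w|\le N$, and $w=u$ outside the support of $\zeta$. Apply the above result in a large box, with
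$$
\tilde a_k^\alpha=\lambda_0\theta\zeta^2(a_k^\alpha+\nu t^2),\qquad \tilde F^\alpha=\lambda_0(\theta\zeta^2F^\alpha+u).
$$
If $\lambda_0\theta\le1$ and $(1+K_1)\theta\le1$, then $K_0$, $K_3$, and $E$ are bounded in terms of $n,\lambda,K$ alone. We obtain a bound for $|\delta^\pm_{t,k}w|$ which is independent of $K_1$ and $\zeta$. Choose $K_1$ larger than this bound. The two conditions on $\theta$ then hold for small $h$.

Finally, let $\zeta\to1$. Along a subsequence, $w$ converges on the lattice to a bounded solution of \eqref{aux1}, which must be $w_t$.
\end{proof}

Fix $t\in(0,h]$. Let $[z]$ be the point of $t\bZ^n$ whose half-open cell contains $z$, and put $w(z)=w_t([z])$. Write $\bar\phi=\gamma*\phi$ and $\Var\phi=\overline{\phi^2}-\bar\phi^2$. By Lemma \ref{lem-lip}, there is $\vartheta=N\varepsilon$, $\vartheta\ge\varepsilon$, such that
$$
2|w(z)-\bar w(X)|\le\vartheta\quad\text{whenever }|z-X|\le3\varepsilon .
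$$
Define
$$
v=\bar w-\vartheta^{-1}\Var w .
$$
The variance is unchanged when a constant is subtracted from $w$. Subtracting a local value of $w$, we see that
\begin{equation}\label{v1}
|v-w|\le N\varepsilon,\qquad |Dv|\le N,\qquad |D^2v|\le N/\varepsilon .
\end{equation}
Let $v_1$ be given by the same formula as $v$, with $\gamma_1$ in place of $\gamma$. By Remark \ref{rem-kernel}, condition \eqref{vcond} holds with $M=N/\varepsilon$. We may also suppose that $|Dv|\le M\varepsilon$.

The purpose of the variance term is to make all translates of $v$ approximate supersolutions.

\begin{lemma}\label{lem-smooth}
For all $\alpha\in A$ and $x,y\in\bR^n$, at the point $x$ we have
$$
T_yv-u-\theta\big[(a_k^\alpha+\nu t^2)\Delta_{t,k}T_yv+F^\alpha(\delta_tT_yv,x)\big]\ge-N\omega(y)/\varepsilon .
$$
\end{lemma}

\begin{proof}
We omit $\alpha$ and the index $t$. Set $X=x+y$, $\omega=\omega(y)$, and
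$$
\tilde\gamma(z)=\gamma(z-X)\Big(1-\frac{2(w(z)-\bar w(X))}{\vartheta}\Big),\qquad
\rho_k^2=\big(\Var\delta_k^+w+\Var\delta_k^-w\big)(X).
$$
Then $0\le\tilde\gamma\le2\gamma(\cdot-X)$, $\int\tilde\gamma\,dz=1$, and $\rho_k\le N$. The identity $\Delta_k(\phi^2)=2\phi\Delta_k\phi+(\delta_k^+\phi)^2+(\delta_k^-\phi)^2$ gives
\begin{equation}\label{gain}
\int\tilde\gamma\,\Delta_kw\,dz=\Delta_kv(X)+\rho_k^2/\vartheta .
\end{equation}
Next, write $\Var w(X)=\int\gamma(z)(w(X+z)-\bar w(X))^2dz$ and factor the difference of squares. This shows that $|\delta_k^\pm\Var w|\le N\varepsilon\rho_k$ at $X$. Hence $|\delta_kv-\delta_k\bar w|\le N\rho_k$ at $X$, and
\begin{equation}\label{grad}
\int\tilde\gamma(z)\,|\delta_kw(z)-\delta_kv(X)|\,dz\le N\rho_k .
\end{equation}

We claim that, for any bounded measurable function $B$,
\begin{equation}\label{parts}
\Big|\int\gamma(z-X)B(z)\Delta_kw(z)\,dz\Big|\le N\rho_k\sup_{|z-X|\le3\varepsilon}\big(\varepsilon^{-1}|B|+|\delta_k^+B|\big).
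\end{equation}
Put $c=\delta_k^+\bar w(X)$ and write $\Delta_kw=\delta_k^-(\delta_k^+w-c)$. Sum by parts, and use
$$
|\delta_k^+\gamma|=\big(\sqrt\gamma+T_{te_k}\sqrt\gamma\big)|\delta_k^+\sqrt\gamma|,\qquad \|\delta_k^+\sqrt\gamma\|_{L_2}\le N/\varepsilon .
$$
The Cauchy--Schwarz inequality gives \eqref{parts} with $\rho_k$ replaced by $\tilde\rho_k$, where
$$
\tilde\rho_k^2=\int(\gamma+T_{te_k}\gamma)(z-X)\,(\delta_k^+w(z)-c)^2dz=\rho_k^2+t^2(\Delta_k\bar w(X))^2 .
$$
The case $B=1$ shows that $|\Delta_k\bar w(X)|\le N\tilde\rho_k/\varepsilon$. Since $t/\varepsilon\le\Lambda^{-4}$ is small, $\tilde\rho_k\le2\rho_k$, and \eqref{parts} follows.

For $|z-X|\le4\varepsilon$, Assumption \ref{A1}(i) gives
$$
|a_k([z])-a_k(x)|\le N\omega^{1/2}\big(\sqrt{a_k(x)}+\omega^{1/2}\big),\qquad
|\delta_k^+a_k([z])|\le N\big(\sqrt{a_k(x)}+\omega^{1/2}\big).
$$
The second factor in the definition of $\tilde\gamma$ is bounded by $N$ there, and its differences are bounded by $N/\varepsilon$. Thus \eqref{parts} implies
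\begin{equation}\label{comm}
\Big|\int\tilde\gamma\,\big(a_k([z])-a_k(x)\big)\Delta_kw\,dz\Big|\le N\rho_k\sqrt{a_k(x)}\,\frac{\omega^{1/2}}{\varepsilon}+N\frac\omega\varepsilon .
\end{equation}

By \eqref{aux1}, for every $z$,
$$
w(z)-u([z])-\theta\big[(a_k([z])+\nu t^2)\Delta_kw(z)+F(\delta w(z),[z])\big]\ge0 .
$$
Integrate this against $\tilde\gamma$. Replacing $w(z)$ with $v(X)$, and $[z]$ with $x$ in $u$ and $F$, costs at most $N\omega^{1/2}\le N\omega/\varepsilon$. For the remaining terms use \eqref{gain}, \eqref{grad}, and \eqref{comm}. We find that the expression in the lemma is at least
$$
\theta\sum_k\Big(\frac{a_k(x)\rho_k^2}{\vartheta}-N\rho_k\sqrt{a_k(x)}\,\frac{\omega^{1/2}}{\varepsilon}\Big)-N\frac\omega\varepsilon .
$$
By Young's inequality this is at least $-N\omega/\varepsilon$. The lemma is proved.
\end{proof}

{\bf Proof of Theorem \ref{thm1}}. Take any $s\in(0,h]$ and $x_0=0$. For each $x\in Z$ choose $\alpha=\alpha(x)$ which attains the supremum in the equation for $w_s$ up to $\varepsilon$. Set
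$$
a_k=a_k^{\alpha(x)}(x),\qquad q_k=a_k+\nu s^2,\qquad F(p)=F^{\alpha(x)}(p,x).
$$
Changing one coordinate at a time, write
$$
F(\delta_sw_s)-F(\delta_sv)=\beta_k\delta_{s,k}(w_s-v),\qquad |\beta_k|\le K\sqrt{a_k},\quad s|\beta_k|\le q_k .
$$
These coefficients define an operator $\cL$ as in Section \ref{sec3}. Put
$$
G_0=u+\theta\big(F(\delta_sv)-\beta_k\delta_{s,k}v\big),\qquad G_1=0 .
$$
Then $\cL w_s\le G_0+\varepsilon$, so that $w_s(0)\le\langle G_0\rangle+\varepsilon$ by \eqref{adj}. Furthermore,
$$
R_y=T_yv-u-\theta\big[q_k\Delta_{s,k}T_yv+F(\delta_sv)+\beta_k\delta_{s,k}(T_yv-v)\big].
$$
Comparing this with Lemma \ref{lem-smooth}, and using $h^2|D^2v|\le N\omega/\varepsilon$, we get $R_y\ge-E_y$, where
\begin{align*}
E_y=N\frac{\omega(y)}\varepsilon+N\theta\sum_k\Big[&a_k|T_y(\Delta_{t,k}-\Delta_{s,k})v|+\sqrt{a_k}\,|T_y(\delta_{t,k}-\delta_{s,k})v|\\
&+\sqrt{a_k}\,|\delta_{s,k}(T_yv-v)|\Big].
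\end{align*}
By the estimates of \eqref{e1}, \eqref{e3}, and \eqref{e5}, we have $\langle E_y\rangle\le N(M+Q/\Lambda)\omega(y)$. Lemma \ref{lem-close} with $B=M$ and \eqref{v1} now give
$$
w_s(0)\le v(0)+N\varepsilon\le w_t(0)+N\varepsilon .
$$

Here $s,t\in(0,h]$ are arbitrary, and so is the point $\bar x$ taken as the origin. Let one of $s,t$ equal $h$ and let the other tend to zero. We obtain $|w_h-u|\le N\varepsilon$ everywhere.

By Lemma \ref{lem-lip}, the truncation in \eqref{aux1} is inactive. Hence $w_h$ satisfies \eqref{scheme} up to an error of at most $(\theta^{-1}+K)\sup|w_h-u|$. By \eqref{stab},
$$
|u-u_h|\le N\varepsilon/\theta=Nh\Lambda^8 .
$$
The theorem is proved.\qed

\section{Proof of Theorem \ref{thm2}}\label{sec6}

In this section $\varepsilon=h\Lambda^2=\eta\Lambda$, and $\gamma$ is the Gaussian kernel of Remark \ref{rem-kernel}(b). We linearize $f^\alpha$ at $u$ by setting
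$$
b_k^\alpha=D_{p_k}f^\alpha(Du,u,x),\qquad g^\alpha=u+\theta\big(f^\alpha(Du,u,x)-b_k^\alpha D_ku\big).
$$
These functions are bounded and Lipschitz continuous with constant $N$, and $|b_k^\alpha|\le K\sqrt{a_k^\alpha}$. For $t\in[0,h]$ consider the equation
\begin{equation}\label{aux2}
w_t=\sup_{\alpha\in A}\big[\theta L_t^\alpha w_t+g^\alpha\big],\qquad L_t^\alpha=(a_k^\alpha+\nu t^2)\Delta_{t,k}+b_k^\alpha\delta_{t,k}.
\end{equation}
For $t=0$, the function $w_0=u$ solves it in the viscosity sense and almost everywhere. For $t>0$ it is a monotone scheme, whose bounded solution satisfies $|w_t|\le N$. As before, $w_t\to u$ pointwise as $t\downarrow0$.

The functions $b^\alpha$ and $g^\alpha$ are only Lipschitz continuous, but a combination of them is smoother. By Taylor's formula in $p$,
$$
g^\alpha(z)+\theta b^\alpha(z)\cdot Du(x)=u(z)+\theta f^\alpha(Du(x),u(z),z)+O(|z-x|^2).
$$
The first two terms on the right are in $C^{1,1}$ as functions of $z$. Hence there are bounded vectors $G^\alpha(x)$ such that
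\begin{equation}\label{H}
g^\alpha(x+y)+\theta\big(b^\alpha(x+y)-b^\alpha(x)\big)\cdot Du(x)=g^\alpha(x)+y\cdot G^\alpha(x)+O(|y|^2).
\end{equation}

We treat two cases at once. In the first, $t=0$ and $\mu$ is Lebesgue measure. In the second, $t=h$ and $\mu$ is $h^n$ times the counting measure on $h\bZ^n$. Set
$$
v(x)=\int\gamma(x-z)w_t(z)\,\mu(dz),\qquad S=\sup_{x\in\bR^n}\int\gamma(x-z)|w_t-u|(z)\,\mu(dz).
$$
Then $S<\infty$, and $S=0$ in the first case.

\begin{lemma}\label{lem-main}
In both cases, for any $s\in(0,h]$ and $x_0\in\bR^n$,
$$
w_s(x_0)\le v(x_0)+N\varepsilon^2+NS/\Lambda .
$$
\end{lemma}

\begin{proof}
{\em Step 1. Smoothness of $v$.} Let $l_x(z)=u(x)+Du(x)\cdot(z-x)$ and $\gamma'=\gamma*\gamma$. The kernel $\gamma'$ dominates, up to a constant, the product of $\gamma$ with any fixed polynomial in $x/\varepsilon$, also after translations by at most $h$. Moreover,
\begin{equation}\label{osc}
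\int\gamma'(x-z)|w_t-l_x|(z)\,\mu(dz)\le S+N\varepsilon^2 .
\end{equation}
By Poisson's summation formula, the $\mu$-integrals of $\gamma$ and its derivatives against affine functions differ from the Lebesgue integrals by less than any fixed power of $h$. Therefore, with $M=N(1+S\varepsilon^{-2})$,
\begin{equation}\label{v2}
|Dv-Du|\le M\varepsilon,\qquad |D^2v|\le M,\qquad |D^3v|\le M/\varepsilon .
\end{equation}
Since $|w_t|\le N$, condition \eqref{vcond} holds by Remark \ref{rem-kernel}.

{\em Step 2. An inequality for $v$.} Fix $\alpha$, omit it from the notation, and integrate the inequality $w_t-\theta L_tw_t-g\ge0$ against $\gamma(x-z)\mu(dz)$. Write
$$
a_k(z)=a_k(x)+Da_k(x)\cdot(z-x)+r_k(z).
$$
We have $(z-x)\gamma(x-z)=\varepsilon^2D_x\gamma(x-z)$. Also, $\Delta_{t,k}$ applied in $z$ to $\gamma(x-z)r_k(z)$ is bounded by $N\gamma'(x-z)$. In the term containing $r_k$ we replace $w_t$ with $w_t-l_x$, sum or integrate by parts twice, and use \eqref{osc}. This gives
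$$
\int\gamma(x-z)(a_k\Delta_{t,k}w_t)(z)\,\mu(dz)=a_k\Delta_{t,k}v+\varepsilon^2Da_k\cdot D\Delta_{t,k}v+O(M\varepsilon^2).
$$
Similarly, one summation by parts gives
$$
\int\gamma(x-z)\big(b_k(z)-b_k(x)\big)\delta_{t,k}(w_t-l_x)(z)\,\mu(dz)=O(M\varepsilon^2).
$$
Since $\delta_tl_x=Du(x)$, the remaining terms are handled by \eqref{H}. Using also $t^2|\Delta_{t,k}v|\le M\varepsilon^2$, we conclude that everywhere
\begin{equation}\label{vineq}
v-\theta\big(a_k\Delta_{t,k}v+b_k\delta_{t,k}v\big)-g\ge\theta\varepsilon^2Da_k\cdot D\Delta_{t,k}v-N(1+\theta M)\varepsilon^2 .
\end{equation}

{\em Step 3. Translations.} For each $x\in Z=x_0+s\bZ^n$ choose $\alpha(x)$ which attains the supremum in the equation for $w_s$ up to $\varepsilon^2$. Let $\cA=L_s^{\alpha(x)}$ and
$$
G_0=g^{\alpha(x)}(x),\qquad G_1=G^{\alpha(x)}(x)+\theta\,Da_k^{\alpha(x)}(x)D_k^2v(x).
$$
By \eqref{adj}, $w_s(x_0)\le\langle G_0\rangle+\varepsilon^2$.

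We use \eqref{vineq} at the point $x+y$ with $\alpha=\alpha(x)$, and move the coefficients back to $x$. Below, functions without arguments are evaluated at $x$, and $\omega=\omega(y)$. Recall that
$$
a_k(x+y)\le2a_k+N|y|^2,\qquad |Da_k(x+y)|\le N(\sqrt{a_k}+|y|).
$$
For each $k$, these inequalities, Taylor's formula for $a_k$, and \eqref{v2} give
\begin{align*}
a_k(x+y)\Delta_{t,k}T_yv={}&(a_k+\nu s^2)\Delta_{s,k}T_yv+y\cdot Da_k\,D_k^2v+O(M\omega)\\
&+O\big(a_k|T_y(\Delta_{t,k}-D_k^2)v|+a_k|T_y(\Delta_{s,k}-D_k^2)v|\big)\\
&+O\big(|y|\sqrt{a_k}\,|D_k^2(T_yv-v)|\big)
\end{align*}
and
$$
\varepsilon^2|Da_k(x+y)|\,|T_yD\Delta_{t,k}v|\le N\varepsilon^2\sqrt{a_k}\,|T_yD\Delta_{t,k}v|+NM\omega .
$$
By \eqref{v2} we also have $|\delta_tT_yv-Du|\le NM\omega^{1/2}$. Hence \eqref{H} yields
\begin{align*}
\theta b_k(x+y)\delta_{t,k}T_yv+g(x+y)={}&\theta b_k\delta_{s,k}T_yv+g+y\cdot G+O\big((1+\theta M)\omega\big)\\
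&+O\Big(\theta\sum_k\sqrt{a_k}\,|T_y(\delta_{t,k}-\delta_{s,k})v|\Big).
\end{align*}

Substituting these three relations into \eqref{vineq}, we obtain $R_y\ge-E_y$. Here $E_y$ is $N(1+\theta M)\omega$ plus a sum of bounded multiples of the expressions integrated in \eqref{e1}--\eqref{e4}; note that $\varepsilon^2=\varepsilon\eta\Lambda$. Since $\theta M\le Q/\Lambda$, Lemma \ref{lem-err} gives
$$
\langle E_y\rangle\le N(1+Q/\Lambda)\omega(y).
$$
By Lemma \ref{lem-close} with $B=1$, we get $\langle G_0\rangle\le v(x_0)+N(1+M/\Lambda)\varepsilon^2$. The lemma is proved.
\end{proof}

{\bf Proof of Theorem \ref{thm2}}. Apply Lemma \ref{lem-main} in the first case, with $s=h$. Since $S=0$ and $|v-u|\le N\varepsilon^2$, we obtain
\begin{equation}\label{upper}
w_h\le u+N\varepsilon^2 .
\end{equation}
Next apply it in the second case and let $s\downarrow0$. This gives
$$
u\le v+N\varepsilon^2+NS/\Lambda\quad\text{in }\bR^n .
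$$
By \eqref{upper}, $|w_h-u|\le u-w_h+N\varepsilon^2$. Therefore, for every $x$,
$$
\int\gamma(x-z)|w_h-u|(z)\,\mu(dz)\le u(x)-v(x)+N\varepsilon^2\le N\varepsilon^2+NS/\Lambda .
$$
Taking the supremum over $x$, we find that $S\le N\varepsilon^2$ for small $h$.

Now let $x$ be a lattice point and keep only the term $z=x$ in the definition of $S$. Its weight is $(2\pi)^{-n/2}(h/\varepsilon)^n$, so that
$$
|w_h-u|\le N(\varepsilon/h)^n\varepsilon^2=Nh^2\Lambda^{2n+4}.
$$
This holds everywhere, because $\bar x$ is arbitrary. In particular, $|\delta_hw_h-Du|\le Nh\Lambda^{2n+4}$.

It remains to return to \eqref{scheme}. Equation \eqref{aux2} with $t=h$ reads
$$
\sup_{\alpha\in A}\big[(a_k^\alpha+\nu h^2)\Delta_{h,k}w_h+f^\alpha(Du,u,x)+b^\alpha\cdot(\delta_hw_h-Du)\big]=\frac{w_h-u}\theta .
$$
By Taylor's formula, $w_h$ satisfies \eqref{scheme} up to an error of at most
$$
N\big(\theta^{-1}|w_h-u|+|\delta_hw_h-Du|^2\big)\le Nh^2\Lambda^{4n+8}.
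$$
An application of \eqref{stab} proves the theorem.\qed

\section{Comments on the sharpness and the scope of the results}\label{sec7}

The powers of $h$ in Theorems \ref{thm1} and \ref{thm2} cannot be increased, even for linear equations. In both examples below $\nu=0$.

For Theorem \ref{thm1}, consider in the plane the equation
$$
(\sin x_2)^2D_1^2u-u+|\sin x_1|=0 .
$$
Its solution is $u(x)=\frac12\int e^{-|\tau|}|\sin(x_1+\tau\sin x_2)|\,d\tau$, which is Lipschitz continuous, and $u(0,h)=h+o(h)$. On the line $x_2=h$, the rescaled values $h^{-1}u_h(jh,h)$ converge to the linearly growing solution of
$$
U_j-(U_{j+1}-2U_j+U_{j-1})=|j|,\qquad j\in\bZ .
$$
This solution is $U_j=|j|+\frac2{\sqrt5}\big(\frac{3-\sqrt5}2\big)^{|j|}$. Hence
$$
(u-u_h)(0,h)=(1-2/\sqrt5)h+o(h).
$$

For Theorem \ref{thm2}, take $u''-u+\cos x=0$ on the line. Then $(u_h-u)(0)=h^2/48+O(h^4)$.

Some domination of the first-order terms is unavoidable. Without it, monotonicity requires a numerical viscosity of order $h$, as in the upwind terms that are also allowed in \cite{Kr07}. Already for linear transport equations, the order is then at most $1/2$ for Lipschitz solutions and at most $1$ for smooth ones.

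The form of the principal part in \eqref{eq} covers all uniformly elliptic Bellman operators, with $a_k^\alpha$ as smooth as the original coefficients. It also covers many degenerate ones; see \cite[Section 9]{Kr07} and \cite{Kr12}.

We do not claim that the powers of the logarithm are optimal. We have not treated boundaries or discretization in time. The proofs use the regularity of the individual weights $a_k^\alpha$, so they do not settle problem (P) of \cite{Kr07} for arbitrary monotone schemes.

\end{document}
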